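\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\E}{\mathbb E}
\newcommand{\PE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\re}{\mathrm{Re}\,}
\begin{document}

\title{Infinitely many Legendre symbols with non-negative partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathcal L^+$ be the set of primes $p$ such that $\sum_{n\le N}\leg np\geq0$ for every $N$. We prove unconditionally that $\mathcal L^+$ is infinite. In particular, infinitely many Fekete polynomials of prime modulus have no zeros in $(0,1)$.
\end{abstract}

\section{Introduction}

For an odd prime $p$ put $\chi_p(n)=\leg np$ and $S_p(x)=\sum_{n\le x}\chi_p(n)$. Borwein, Choi and Coons \cite{BCC} considered the set
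\[
\mathcal L^+=\{p:\ S_p(x)\ge0\text{ for all }x\}=\{3,7,11,23,31,47,\ldots\}.
\]
The interest in this property goes back to Fekete. The polynomial $f_p(t)=\sum_{n<p}\chi_p(n)t^n$ equals $(1-t)(1-t^p)\sum_n S_p(n)t^n$. For $p\in\mathcal L^+$ it is therefore positive on $(0,1)$, and then $L(s,\chi_p)>0$ for all $s>0$.

Baker and Montgomery \cite{BM} showed that Fekete polynomials usually do vanish in $(0,1)$. Kalmynin \cite{Kal} obtained a quantitative bound for $\mathcal L^+$.

\begin{theorem}[Kalmynin]
We have $|\mathcal L^+\cap[1,x]|\ll\pi(x)(\ln\ln x)^{-c+o(1)}$ with $c\approx0.0368$.
\end{theorem}

He also pointed out that $\mathcal L^+$ is not known to be infinite, a problem which motivates the work of Kucheriaviy \cite{Kuch}. The weaker statement that infinitely many Fekete polynomials, of arbitrary discriminant, have no zeros in $(0,1)$ is called Fekete's hypothesis by Klurman, Lamzouri and Munsch \cite{KLM}; see also Sarnak \cite{Sar}. They construct many discriminants up to $x$ for which there are no zeros in $(0,1-(\ln x)^{-\sqrt e+\varepsilon})$. In this paper we settle the problem for $\mathcal L^+$ itself.

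\begin{theorem}
The set $\mathcal L^+$ is infinite. More precisely, $|\mathcal L^+\cap[1,x]|\ge x^{1-o(1)}$ along an unbounded sequence of $x$.
\end{theorem}

\begin{corollary}
For infinitely many primes $p$ the polynomial $f_p$ has no zeros in $(0,1)$. Infinitely many of the character-like functions of \cite{BCC} have non-negative partial sums.
\end{corollary}

We weight the primes so that $\chi_p(q)$ is biased towards $1$ for small $q$. After this, $S_p(x)/\sqrt x$ is governed by a function $g$ of $v\approx2\ln x/\ln p$. No available weight makes the positivity of $g$ for $v\asymp1$ almost certain. Instead we approximate one Dirichlet polynomial $\Psi$, for every $v$, by a multiple $g(v)M_v$. If $g(v)=0$, the error of approximation is $\Psi$ itself. An explicit mean square calculation shows that this cannot happen for all primes.

Several ingredients are borrowed. The weight is a resonator in the sense of Soundararajan \cite{Res}, truncated as in \cite{RS}, and $M_v$ contains a mollifier. The use of Poisson summation comes from \cite{Sound}, see also \cite{CS}, and its combination with Selberg's sieve for prime conductors is due to Baluyot and Pratt \cite{BP}. The determinants in Section 2 are a continuous version of the expansion of moments in symplectic characters \cite{BG}. The role of smooth numbers for very short sums is as in \cite{KLM,Kuch}.

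\section{Biased primes}

Fix a sufficiently small $\delta>0$, let $T$ be large and put
\begin{gather*}
K=[T^{\delta^3}],\quad U=T^{\delta^2},\quad y=T^\delta,\quad\theta=1.0002,\quad X=e^{2\theta T},\\
w_k=10^{-6}k^{-3},\quad z=e^{w_KT}.
\end{gather*}
The letters $p,q$ denote primes, and exponents $O(1)$ do not depend on $\delta$. All smooth cutoffs belong to a Gevrey class, so that their Fourier transforms decay like $\exp(-|t|^{2/3})$.

For $k<K$ let $I_k$ be the set of $q$ with $w_{k+1}<\ln q/T\le w_k$, and let $I_K$ consist of the $q\in(y,z]$. Put $a(q)=k$ on $I_k$ and $a(q)=0$ for $q>z$. For a real completely multiplicative $f$ define
\[
Q_k=k\sum_{q\in I_k}\frac{f(q)}{\sqrt q},\qquad
W(f)=\prod_{2<q\le y}\frac{f(q)+f(q)^2}2\ \prod_{k\le K}\ \sum_{j\le\ell_k}\frac{Q_k^j}{j!},
\]
where $\ell_k=150k$ for $k<K$ and $\ell_K=2[K^{5/2}]$. The $\ell_k$ are even, so $W\ge0$ when $f$ takes the values $0,\pm1$.

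By a \emph{polynomial of degree $d$} we mean a sum $\sum c_nf(n)/\sqrt n$ over $n\le e^{(d+o(1))T}$ with $|c_n|\le e^{O(y)}\tau_K(n)$. Thus $W$ has degree less than $0.00025$.

Take a smooth $\Phi\ge0$ supported in $[1,2]$, with integral $1$, and put
\[
\varpi(d)=\int\Phi(\lambda)\Phi(d/X_\lambda)X_\lambda^{-1}d\lambda,\qquad X_\lambda=Xe^{\lambda\sqrt T}.
\]
Let $\PP$ be the probability measure on primes $p\equiv7\pmod8$ proportional to $\varpi(p)W(\chi_p)$, and let $\PE$ be its expectation, with $f=\chi_p$. An event is \emph{negligible} if its probability is $O(T^{-A})$ for every $A$.

We compare $\chi_p$ with two random models, both having independent values $f(q)=\pm1$. Under $\E$ we have $f(2)=1$ and the other signs are uniform. Under $\E_*$ we have $f(q)=1$ for $q\le y$ and $\E_*f(q)=\tanh(a(q)/\sqrt q)$ for $q>y$. Thus $\E_*$ is $\E$ weighted by the function $W_\infty$ obtained from $W$ by taking all $\ell_k=\infty$. We write $\|\cdot\|_m$ for the $L^m$-norm under $\E_*$. Let $L(s)=\sum f(n)n^{-s}$ and
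\begin{gather*}
B_*(s)=\prod_{q\le y}(1-q^{-s})^{-1}\exp\sum_{q>y}\frac{a(q)}{q^{1/2+s}},\\
B(\alpha)=\prod_{k\le K}\exp\int_0^{w_k}\frac{e^{-\alpha t}-1}t\,dt,\qquad
F(\alpha)=\kappa\,\frac{L(1/2+\alpha/T)}{B(\alpha)}.
\end{gather*}
The positive number $\kappa=T^{O(1)}/B_*(1/2)$ is chosen in Lemma 1. Note that $|B(\alpha)|^{\pm1}\le e^{O(K)}(1+|\alpha|)^K$ for $\re\alpha\ge0$.

We also need a smoothing factor. Take the de la Vall\'ee Poussin kernel whose Fourier transform is $1$ on $[-2U,2U]$ and $0$ outside $[-3U,3U]$. Multiply it by an even cutoff which equals $1$ at $0$ and is supported in $[-U^{-1/2},U^{-1/2}]$. The product has bounded $L^1$-norm. Its Laplace transform $\phi$ is even and entire, and in any fixed vertical strip
\[
\phi(\alpha)=1+O(e^{-U^{1/5}})\quad(|\alpha|\le U),\qquad
\phi(\alpha)\ll e^{-|\alpha|^{1/5}}\quad(|\alpha|\ge4U).
\]
Integrating over vertical lines in $\re\alpha\ge1$, define two polynomials of degree $v$:
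\[
g(v)=\frac1{2\pi i}\int F(\alpha)\phi(\alpha)e^{\alpha v}d\alpha,\qquad
G(v)=\frac1{2\pi i}\int B(\alpha)F(\alpha)\phi(\alpha)e^{\alpha v}d\alpha.
\]
The second is a smoothed character sum, and the first is the same sum with the bias removed. Theorem 2 will be deduced from the following result.

\begin{theorem}
There are arbitrarily large $T$ such that, with $\PP$-probability at least $T^{-O(1)}$,
\[
|G(v)|\ge K^{-8K}\qquad\text{for all } w_K/1000\le v\le1.0004.
\]
\end{theorem}

In the rest of this section we compute mean values.

\begin{lemma}
For fixed $m$ and $\re s\ge1/2+1/T$ we have $\|L(s)^{\pm1}\|_m\le T^{O(1)}|B_*(s)|^{\pm1}$. One can choose $\kappa$ so that
\begin{equation}\label{ratio}
\E_*\frac{\prod F(\alpha_i)}{\prod F(\beta_j)}=(64+O(y^{-1/4}))
\frac{\prod_{i,j}(\alpha_i+\beta_j)}{\prod_{i\le i'}(\alpha_i+\alpha_{i'})\prod_{j<j'}(\beta_j+\beta_{j'})}
\end{equation}
whenever there are at most two $\beta_j$, four more $\alpha_i$ than $\beta_j$, and all of them have real part at least $1$ and modulus at most $T^{2/3}$.
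\end{lemma}

\begin{proof}
Put $\Sigma_n=\sum q^{-n\alpha_i/T}-\sum q^{-n\beta_j/T}$. The expectation of any fixed ratio of values of $L$ is an Euler product. The logarithm of its factor at $q>y$ is
\[
q^{-1}\left(a(q)\Sigma_1+\tfrac12\Sigma_1^2+\tfrac12\Sigma_2\right)+O(K^3q^{-4/3}).
\]
The first term and the primes $q\le y$ give the corresponding ratio of values of $B_*$, and the first assertion follows. For $|\alpha|\ll T^{2/3}$, $\re\alpha\geq 1$, Mertens' estimates give
\begin{gather*}
\frac{B_*(1/2+\alpha/T)}{B_*(1/2)}=B(\alpha)(1+O(T^{-1/4})),\\
\sum_{q>y}q^{-1-\alpha/T}=\ln\frac T\alpha+c_y+O(T^{-1/4}),
\end{gather*}
with $c_y\ll\ln\ln y$ independent of $\alpha$. In each case of \eqref{ratio} the quantity $\ln T+c_y$ occurs with total coefficient $10$, so one $\kappa$ serves for all of them.
\end{proof}

To pass from $W_\infty$ to $W$ we use the identity
\begin{equation}\label{trunc}
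\sum_{j\le\ell}\frac{Q^j}{j!}=e^Q-\frac1{2\pi i}\oint_{|\lambda|=2}\frac{e^{\lambda Q}\,d\lambda}{\lambda^{\ell+1}(\lambda-1)}.
\end{equation}
It writes $W$ as $W_\infty$ plus an average of similar weights in which some blocks $I_k$ are \emph{altered}, that is, $a(q)=k$ is replaced by $\lambda_kk$ with $|\lambda_k|=2$. An altered block comes with mass at most $2^{-\ell_k}$. For $k<K$ we have $\sum_{q\in I_k}1/q\le3/k$, so the alteration multiplies $\E W_\infty$ by a factor of modulus at most $e^{4.5k}$. Altering $I_K$ changes our Euler products by at most $\exp(O(K^2\ln T))$, and $2^{-\ell_K}$ makes such terms insignificant. Hence $|\E W/\E W_\infty-1|<10^{-20}$, and in the same way $\|W/W_\infty\|_2\ll1$.

\begin{lemma}
There are $c>0$ and arbitrarily large $T$ such that for all polynomials $Z$ of degree at most $2.00001$
\[
\PE Z=\E(WZ)/\E W+O(e^{-c\sqrt T}).
\]
In particular, $\PE Z\ll\|Z\|_2+e^{-c\sqrt T}$.
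\end{lemma}

\begin{proof}
By Page's theorem there are arbitrarily large $T$ for which no $L$-function of conductor at most $e^{\sqrt T}$ has a real zero exceeding $1-c_0/\sqrt T$. Indeed, if such a zero exists, increase $T$ until it lies on the boundary. From now on $T$ is of this kind.

The coefficients of $WZ$ are at most $e^{O(y)}\tau_{2K}(n)$. Remove from $n$ its square factors and powers of $2$; this costs a factor $e^{O(y)}$. For squarefree $n$ we have $\tau_{2K}(n)\le e^{O(y)}n^{2\delta^2}$. By partial summation it suffices to prove, for $x=X^{1+o(1)}$ and $1\le N\le e^{2.0003T}$, that
\[
\sum_{\substack{N<n\le2N\\ n\text{ odd, squarefree}}}\Big|\sum_{\substack{d\le x\\ d\equiv7\ (8)}}\Lambda(d)\leg dn\Big|\ll xN^{1/2-c_1}e^{-c\sqrt T}
\]
with an absolute $c_1>0$.

For $N\le e^{c_2\sqrt T}$ this is the prime number theorem for progressions. For $e^{c_2\sqrt T}<N\le x^{1/10}$ the left side is $\ll x\ln^4x$ by Vaughan's mean value theorem \cite[Ch.~28]{Dav}. For larger $N$ apply Vaughan's identity with both parameters equal to $V=x^{10^{-5}}$. By the P\'olya--Vinogradov inequality the linear sums contribute $\ll x^\varepsilon V^2N^{3/2}$. By Cauchy's inequality and the quadratic large sieve \cite{HB}, a bilinear sum with variables of sizes $D_1,D_2\ll x/V$ contributes $\ll x^{1/2+\varepsilon}(N+D_1)^{1/2}(N+D_2)^{1/2}$. Both bounds save a fixed power of $x$ over $x\sqrt N$.
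\end{proof}

Taking $Z=W$ and using Cauchy's inequality, we get for any set $\mathcal A$ of primes
\begin{equation}\label{count}
\PP(\mathcal A)^2\le|\mathcal A|X^{-1+o(1)}.
\end{equation}

Next we interpret \eqref{ratio} as a scalar product. Let
\[
\mathcal H_2=L^2(u_1>u_2>0),\qquad\mathcal H_3=L^2(u_1>u_2>u_3>0,\ r>0),
\]
with functions extended antisymmetrically in the $u_i$. Put $e_i(u)=e^{-\alpha_iu}$, and let $e_1\wedge e_2$ and $e_1\wedge e_2\wedge e_3$ be the determinants $\det(e_i(u_j))$. We attach to ratios of values of $F$ the following vectors of $\mathcal H_3\oplus\mathcal H_2$:
\begin{align}
F(\alpha_1)F(\alpha_2)&\mapsto\frac{2\,e_1\wedge e_2}{\alpha_1\alpha_2(\alpha_2^2-\alpha_1^2)},\label{v2}\\
\frac{F(\alpha_1)F(\alpha_2)F(\alpha_3)}{F(\beta)}&\mapsto
\frac{\prod(\beta^2-\alpha_i^2)}{\prod\alpha_i\prod_{i<j}(\alpha_j^2-\alpha_i^2)}
\Big\{(e_1\wedge e_2\wedge e_3)e^{-\beta r}\notag\\
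&\qquad\quad\oplus\Big(\frac{e_2\wedge e_3}{\beta-\alpha_1}-\frac{e_1\wedge e_3}{\beta-\alpha_2}+\frac{e_1\wedge e_2}{\beta-\alpha_3}\Big)\Big\}.\label{v3}
\end{align}
The bilinear scalar product of two such vectors is exactly the main term of \eqref{ratio}. This follows from Cauchy's determinant and the identity
\begin{equation}\label{rank}
\frac1{\alpha+\alpha'}+\frac{\beta+\beta'}{(\beta-\alpha)(\beta'-\alpha')}
=\frac{(\alpha+\beta')(\alpha'+\beta)}{(\alpha+\alpha')(\beta-\alpha)(\beta'-\alpha')};
\end{equation}
note that \eqref{v2} is the case $\beta=\alpha_3$ of \eqref{v3}.

The polynomials whose mean squares we need are contour integrals of the left sides of \eqref{v2} and \eqref{v3}, with a factor $\phi(\alpha_i)$ for each $F(\alpha_i)$. The \emph{profile} of such a polynomial $Z$ is the corresponding inverse Laplace transform of the right sides, with the factors $\phi$ omitted. We write $\langle Z,Z'\rangle$ and $\|Z\|$ for scalar products and norms of profiles, and $\|Z\|_\PP=(\PE Z^2)^{1/2}$.

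For example, $g(v)g(w)$ has degree $v+w$ and profile
\begin{equation}\label{area}
\psi_{v,w}=\mathrm{area}\{(a,b)\in[0,v]\times[0,w]:\ |a-b|\le u_1-u_2,\ a+b\ge u_1+u_2\}.
\end{equation}
Conversely, a piecewise polynomial $\psi\in\mathcal H_2$ supported in $u_1+u_2\le d$ is the profile of a polynomial $[\psi]$ of degree $d$. To obtain it, integrate $F(\alpha_1)F(\alpha_2)\phi(\alpha_1)\phi(\alpha_2)$ against
\[
\frac{\alpha_1\alpha_2(\alpha_2^2-\alpha_1^2)}{4(2\pi i)^2}\int_0^\infty\!\!\int_0^\infty\psi\, e^{\alpha_1u_1+\alpha_2u_2}du_1du_2.
\]
The only other polynomials of this kind that we use are $\Psi$ and $g(v)M_\beta$ from Section 3, together with linear combinations and first derivatives in the parameters. All the profiles are bounded, piecewise smooth and exponentially decaying in $r$, with constants $K^{O(1)}$. Restoring the factors $\phi$ averages them over shifts of size $O(U^{-1/2})$, which changes them by $O(U^{-1/5})$ in norm.

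\begin{lemma}
If the degrees of two such polynomials have sum at most $2.00001$, then
\[
|\PE ZZ'-\langle Z,Z'\rangle|\le10^{-9}\|Z\|\|Z'\|+O(U^{-1/6}).
\]
\end{lemma}

\begin{proof}
Use Lemma 2 and \eqref{trunc}. The decay of $\phi$ restricts all integrals to $|\alpha_i|\le4U$. Hence the unaltered term gives $\langle Z,Z'\rangle$, the error in \eqref{ratio} contributing $U^{O(1)}y^{-1/4}$.

Altering $I_k$, $k<K$, has the effect of multiplying $F(\alpha)$ by
\[
b(\alpha)=\exp\Big((\lambda_k-1)k\int_{w_{k+1}}^{w_k}e^{-\alpha t}\frac{dt}t\Big),
\]
and $|b|^{\pm1}\le e^9$ in the right half-plane. So the maps $e^{-\alpha u}\mapsto b(\alpha)^{\pm1}e^{-\alpha u}$ extend to operators on $L^2(0,\infty)$ of norm at most $e^9$. Next, $(\ln b(\alpha)-\ln b(\beta))/(\beta-\alpha)$ is the double Laplace transform of $(\lambda_k-1)k/(u+r)$ restricted to $w_{k+1}<u+r\le w_k$. Therefore $(b(\alpha)/b(\beta)-1)/(\beta-\alpha)$ is the transform of a function of $L^2$-norm at most $e^{18}\sqrt{27k}$. Integration against this function maps $\mathcal H_3$ to $\mathcal H_2$ with norm at most $9e^{18}\sqrt k$.

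It follows that the alteration acts on the vectors \eqref{v2}, \eqref{v3} by an operator of norm at most $e^{36}(1+9\sqrt k)$. It remains to note that
\[
\sum_ke^{72}(1+9\sqrt k)^2e^{4.5k}2^{-150k}<10^{-9}/3.\qedhere
\]
\end{proof}

For longer polynomials we only have upper bounds. For $\psi\in\mathcal H_2$ of compact support put
\[
\mathcal Q(\psi)=\|\psi\|^2-\frac1{2\pi i}\int e^{-2\theta u}\frac{B(-u)}{B(u)}
\int_0^\infty\Big(\int_0^\infty\psi(u_1,u_2)e^{uu_1}du_1\Big)^2du_2\,du,
\]
where the outer integral is over any vertical line.

\begin{lemma}
\textup{(i)} Let $Z=\int\mathcal V(\alpha)\prod_{i\le m}L(1/2+\alpha_i/T)\,d\alpha$, with $\re\alpha_i=2$, be a Dirichlet polynomial of length $N$ which is non-negative for all real $f$. Suppose that $\int|\mathcal V|\le X^{o(1)}$ and that $\mathcal V$ decays rapidly for $|\alpha|>H$. Assume either $m=4$, $N\le X^{1.7}$, $H=X^{o(1)}$, or $m=2$, $N\le X^{1.5}$, $H\le X^{0.42}$. Then
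\[
\PE Z\le T^{O(1)}\int|\mathcal V(\alpha)|\prod|B_*(1/2+\alpha_i/T)|\,|d\alpha|+X^{-c}.
\]
\textup{(ii)} If $Z$ is a combination of the polynomials $g(v)g(w)$, $g'(v)g(w)$ and $[\,\cdot\,]$, with degree at most $1.201$ and profile $\psi$, then
\[
\PE Z^2\le5.02\,|\mathcal Q(\psi)|+10^{-8}\|\psi\|^2+o(1).
\]
\end{lemma}

\begin{proof}
In (ii) we apply the argument to $Z^2$, so that $m=4$. Take a smooth $h$ with $h(0)=1$, vanishing beyond $0.399$, such that $2\theta\int_0^\infty h'^2<5.019$. In (i) take instead any such $h$ vanishing beyond $0.001$, without the last condition. Majorize the primes by
\[
\Big(\sum_{\substack{l\mid d\\ q\mid l\Rightarrow q>y}}\mu(l)h(\ln l/T)\Big)^2=\sum_{l\mid d,\ l\le D}\nu_l,
\]
and put $f(n)=\leg nd$. Since $f(2)=1$, only odd $n$ matter. Poisson summation gives
\[
\sum_{\substack{l\mid d\\ d\equiv7\ (8)}}\leg nd\Phi\Big(\frac dX\Big)
=\frac X{8ln}\sum_{k\in\mathbb Z}\hat\Phi\Big(\frac{kX}{8ln}\Big)G_k(n)\sum_{b=\pm1,\pm2}c_b(lk)\leg{bl}n,
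\]
and likewise with $X_\lambda$ in place of $X$. Here $\hat\Phi(\xi)=\int\Phi(x)e^{-2\pi ix\xi}dx$, and the $c_b$ are defined by
\[
\sum_bc_b(j)\leg bn=\leg{-2}n\varepsilon_ne^{-2\pi ijn/8},
\]
where $\varepsilon_n=1,i$ for $n\equiv1,3\pmod4$. The Gauss sum $G_k(n)$ is multiplicative in $n$, and $G_0(n)$ is $\varphi(n)$ for squares and $0$ otherwise. If $q^a\parallel k$, then
\[
G_k(q^j)=\begin{cases}\varphi(q^j),&j\le a\text{ even},\\-q^a,&j=a+1\text{ even},\\\leg{k/q^a}qq^{a+1/2},&j=a+1\text{ odd},\end{cases}
\]
and $G_k(q^j)=0$ in the other cases \cite[Lemma 2.3]{Sound}.

\emph{Terms with $blk$ not a square.} Write $n=n_0n_1\cdots n_m$, where $n_0$ comes from $W$, and localize $n_1,\dots,n_m$ smoothly and dyadically, with product $N'\le N$. Only $|k|\le ln_0N'X^{\varepsilon-1}$ matter. The Dirichlet series of $\leg{bl}nG_k(n)/\sqrt n$ in $n_1,\dots,n_m$ is $\prod L(s_i,\leg{blk}\cdot)$ times a factor which is holomorphic and $\ll X^\varepsilon\sqrt{n_0}$ for $\re s_i\ge1/2+\varepsilon$. We move to these lines and use Heath-Brown's bound \cite[Theorem 2]{HB}
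\[
\sum_\chi|L(\sigma+it,\chi)|^4\ll(Q(1+|t|))^{1+\varepsilon}\qquad(1/2\le\sigma\le1)
\]
for the real primitive characters of conductor at most $Q$, with H\"older's inequality. Summing over $n_0\le e^{0.00025T}$ trivially, we get
\[
\ll X^{\varepsilon}e^{0.0005T}D\sqrt N\,H^{m/4}\ll X^{1-c}.
\]
In (ii) this holds because $0.0005+0.798+1.201<2\theta$.

\emph{Main terms.} Let $\E_u$ be the formal expectation under which the $f(q)$, $q>2$, are independent, equal to $0$ with weight $1/q$ and to $\pm1$ with weights
\[
\tfrac12\big(1-1/q\pm(q^{u/T}-q^{-u/T})/\sqrt q\big).
\]
The values of $G_k$ show that $G_0(n)/n=\E_0f(n)$ and that, with $s=u/T$,
\[
n^{s-1}\sum_{j\text{ odd}}G_{j^2}(n)j^{-2s}=(1-4^{-s})\zeta(2s)\,\E_uf(n).
\]
By Mellin inversion, the terms with $k=0$ and $k=blj^2$ therefore give
\[
1_{(l,n)=1}\frac X{8l}\Big(\E_0f(n)+\frac1{2\pi i}\int\gamma(s)X^{-s}\E_{sT}f(n)\,ds\Big),
\]
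where
\[
\gamma(s)=\sum_b\Big(\sum_{j\ge1}c_b(bj^2)j^{-2s}\Big)\int_0^\infty\hat\Phi(bt/8)t^{s-1}dt.
\]
This function decays rapidly on vertical lines. Its residue at $0$ is $-\frac12\sum_bc_b(0)=-\frac12$. It has no pole at $s=1/2$. Indeed, the mean of $c_b(bj^2)$ over $j$ and the integral at $s=1/2$ are each a positive multiple of $e^{-\pi i\,\mathrm{sgn}(b)/4}$, with multiples depending only on $|b|$, so $b$ and $-b$ cancel. Hence we may take $\re u$ to be any fixed number in $(0,\re\alpha_i)$.

Now apply \eqref{trunc}, write $h(t)$ as an average of the functions $e^{-(1+i\xi)t}$, and compute the Euler products as in Lemma 1. For $q>y$ the logarithm of the local factor acquires the terms
\[
q^{-1}(q^{u/T}-q^{-u/T})(a(q)+\Sigma_1)+q^{-1}(q^{-\zeta-\zeta'}-q^{-\zeta}-q^{-\zeta'}),
\]
where $\zeta=(1+i\xi)/T$ and $\zeta'=(1+i\xi')/T$. A prime $2<q\le y$ gives an extra factor $1-1/q+(q^{u/T}-q^{-u/T})/\sqrt q$. For $q\le z$ the real part of $q^{u/T}-q^{-u/T}$ is $O(\ln q/T)$. So the new factors have product at most $T^{O(1)}$ in modulus, apart from a factor $O(1)$ for each altered block. This proves (i).

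For (ii), the average over $X_\lambda$ restricts us to $|u|\le T^{3/5}$. In this range the sum over $l$, divided by the mass $(4\ln X)^{-1}$ of the primes, gives $2\theta\int_0^\infty h'^2+o(1)$. Passing from $\E_0$ to $\E_u$ multiplies \eqref{ratio} by
\[
\frac{B(-u)}{B(u)}\prod_{i\le4}\frac{\alpha_i+u}{\alpha_i-u}.
\]
By \eqref{rank} with $\beta=\beta'=u$, the last product turns $\|\psi\|^2$ into
\[
\|\psi\|^2+2u\int_0^\infty\Big(\int_0^\infty\psi e^{uu_1}du_1\Big)^2du_2.
\]
This is integrated against $-e^{-2\theta u}B(-u)/(2uB(u))$, times a cutoff tending to $1$. The second summand, together with the term $k=0$, gives $\mathcal Q(\psi)$.

For the first summand move to $\re u=10^6$. There $|B(-u)/B(u)|\le e^3$, and the logarithmic derivative of this ratio is at most $6\sum_k\min(w_k,1/|u|)$. One integration by parts gives less than $e^{-10^6}\|\psi\|^2$. The altered terms are bounded as in Lemma 3, since $|b(-u)/b(u)|\le e^{22}$ for $0\le\re u\le10^6$.
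\end{proof}

\section{Proof of Theorem 3}

Our reference polynomial, of degree $1$, is
\[
\Psi=\frac{2\sqrt{1680}}{2\pi i}\int F(\alpha)^2\phi(\alpha)^2e^\alpha d\alpha.
\]
Write $x=u_1+u_2$. By \eqref{v2}, $\alpha^3F(\alpha)^2\mapsto(u_1-u_2)e^{-\alpha x}$. So $\Psi$ has profile $\sqrt{1680}\,(u_1-u_2)(1-x)_+^2$, and $\|\Psi\|=1$.

We first treat the long sums. Let $\Gamma$ be the broken line in the $(v,w)$-plane with vertices $(1.0004,\frac15)$, $(\frac45,\frac15)$, $(\frac12,\frac12)$. Every number in $[\frac15,1.0004]$ is a coordinate of some point of $\Gamma$.

\begin{lemma}
Let $\mathcal B$ be the event that $|g(v)g(w)|\le10^{-6}|\Psi|$ at some point of $\Gamma$. Then $\PE\Psi^21_{\mathcal B}\le0.7$.
\end{lemma}

\begin{proof}
We choose a continuous positive function $c$ on $\Gamma$, with $c\le500$, and put $Y=c\,g(v)g(w)$. Let $\Psi_1$ be the sum of the values of $Y$ at the two ends. On $\mathcal B$ we have
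\begin{equation}\label{path}
|\Psi_1|\le\int_\Gamma|dY|+0.001|\Psi|.
\end{equation}

\emph{The first segment.} Here we take $c=0.7\cdot5^3$ and put $\psi=5^3\psi_{v,1/5}$. Write $\psi=\psi_0+\psi_-+\psi_+$, where
\[
\psi_0(u_1,u_2)=\psi(\theta+|u_1-\theta|,u_2)\qquad(u_1>u_2),
\]
and $\psi_-$, $\psi_+$ are the parts of $\psi-\psi_0$ in $x\le1$ and in $x>1$. Use the coordinates
\[
t=5(\theta-v),\qquad a=5(\theta-u_1),\qquad b=1-5u_2,
\]
so that $-0.001\le t\le1.001$, and let a prime denote $d/dt$. By \eqref{area}, $\psi-\psi_0$ is supported in $a,b\ge0$, where it equals
\[
5\int_{-a}^a(b-|\xi-t|)_+d\xi-5(1-5u_1)_+^2.
\]
If $\theta$ were $1$, the region $x>1$ would be $a+b<1$. In that case integration gives $\|\psi_+\|=1/12$ at $t=0$ and, for $0\le t\le1$,
\begin{equation}\label{pm}
\begin{aligned}
\|\psi_+'\|^2&=\tfrac1{24}\big((1-t)^3(9t-1)+(1-3t)_+^4\big),\\
\|\psi_-'\|^2&=\tfrac16\big(1-2(1-t)^4+(1-2t)_+^4\big)-\|\psi_+'\|^2.
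\end{aligned}
\end{equation}
The square roots of these expressions have integrals $0.0919$ and $0.3017$ (see Table 1). The true region is $a+b<1.001$. This can only decrease $\|\psi_-'\|$, and by homogeneity it increases the bounds for $\psi_+$ by a factor at most $1.001^3$. Thus
\[
\int\|\psi_-'\|dt\le0.304,\qquad\int\|\psi_+'\|dt\le0.093,\qquad\|\psi_+\|\le0.084\text{ at }v=1.0004.
\]

The polynomial $[\psi_-]$ has degree $1$, so Lemma 3 applies to it. For the remainder $Z_+=5^3g(v)g(1/5)-[\psi_-]$ we claim that
\begin{equation}\label{plus}
\|Z_+\|_\PP\le2.241\|\psi_+\|+0.001,\qquad\|Z_+'\|_\PP\le2.241\|\psi_+'\|+0.001.
\end{equation}
Apply Lemma 4(ii) separately to $[\psi_+]$ and to $Z_+-[\psi_+]$, whose profile is $\psi_0$. In the integral defining $\mathcal Q$, the part with $u_2>1/5$ has $u_1\le1/5$, and it is exponentially small on the line $\re u=10^6$. On the same line, Plancherel's theorem and the bound $|\psi_+|\le10a$ give $|\mathcal Q(\psi_+)-\|\psi_+\|^2|<10^{-10}$.

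For $\psi_0$ take $u=i\tau$. The function $\psi_0$ is even about $u_1=\theta$, so $\int\psi_0e^{i\tau(u_1-\theta)}du_1$ is real. The ratio $B(-i\tau)/B(i\tau)$ has modulus $1$ and argument at most $2|\tau|\sum w_k$ in absolute value. By Plancherel's theorem again,
\[
|\mathcal Q(\psi_0)|\le2\Big(\sum w_k\Big)^2\|\partial\psi_0/\partial u_1\|^2+10^{-10}<10^{-9}.
\]
The same bounds hold for $\psi_+'$ and $\psi_0'$, and \eqref{plus} follows. So the first segment contributes to $\int\|dY\|_\PP$ at most
\[
0.7\,(0.304+2.241\cdot0.093+0.0011)<0.360.
\]

\emph{The second segment.} Here $v=1-w$, so $Y$ has degree $1$. From \eqref{area},
\begin{align*}
n(w)&=\|\psi_{1-w,w}\|^2=\tfrac15w^5-\tfrac7{20}w^6+\tfrac1{180}(3w-1)_+^6,\\
n_1(w)&=\|\tfrac d{dw}\psi_{1-w,w}\|^2=\tfrac43w^3-3w^4+\tfrac13(3w-1)_+^4.
\end{align*}
The radial projection of this curve to the unit sphere has length
\begin{equation}\label{length}
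\int_{1/5}^{1/2}\sqrt{n_1/n-(n'/2n)^2}\,dw<0.7.
\end{equation}
At $w=1/5$ we have $\|Y\|^2=0.7^2\cdot0.65=0.3185$. Unroll the cone over the curve into a plane, and choose $c$ so that the profile of $Y$ moves along a straight line to a point of norm $1$. Then $c\le n^{-1/2}<500$, and the contribution to $\int\|dY\|_\PP$ is less than $0.675$, because
\[
1.3185-2\sqrt{0.3185}\cos0.7<0.6748^2.
\]
By \eqref{path}, we conclude that $\|\Psi_11_{\mathcal B}\|_\PP\le1.037$.

\emph{The ends.} At $(\frac12,\frac12)$ the profile of $Y$ is $\psi_*=\sqrt{1152}\,\psi_{1/2,1/2}$. At the other end, $\psi_-$ is within $0.002$ in norm of
\[
\psi_{**}=5^3\big((\tfrac15-u_2)_+^2-(\tfrac15-u_1)_+^2-(u_1-u_2-\tfrac45)_+^2\big)1_{x\le1}.
\]
With $w=1/5$ one finds
\begin{align*}
\|\psi_{**}\|^2&=\tfrac{73}{90}-\tfrac1{144},\qquad\langle\Psi,\psi_*\rangle=\tfrac{19}{26880}\sqrt{1680\cdot1152}\approx0.98335,\\
\langle\Psi,\psi_{**}\rangle&=\sqrt{1680}\,\big(\tfrac1{36}-\tfrac w{18}+\tfrac{w^2}{20}-\tfrac{w^3}{40}+\tfrac{w^4}{180}\big)\approx0.75727,\\
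\langle\psi_*,\psi_{**}\rangle&=\sqrt{1152}\,\big(\tfrac1{36}-\tfrac w{24}+\tfrac{w^2}{60}+\tfrac{w^3}{720}\big)\approx0.68297.
\end{align*}
So $\psi_*+0.7\psi_{**}$ has a component $1.5134\ldots$ along $\Psi$ and an orthogonal component of norm less than $0.2444$.

The remaining part $0.7Z_+$ of $\Psi_1$ has $\PP$-norm at most $0.1325$ by \eqref{plus}. Its degree is $1.2004$ and its profile is supported in $x\ge0.8$. By Lemma 3 it is almost orthogonal to the part of $\Psi$ in $x\le0.799$, and the rest of $\Psi$ has norm at most $0.104$. Hence the orthogonal decomposition $\Psi_1=\mu\Psi+R$ in $L^2(\PP)$ satisfies $\mu\ge1.498$ and $\|R\|_\PP\le0.379$.

Rescale $\Psi$ by a factor within $10^{-9}$ of $1$ so that $\|\Psi\|_\PP=1$, and put $s=\PE\Psi^21_{\mathcal B}$. By orthogonality, $|\PE R\Psi1_{\mathcal B}|\le\sqrt{s(1-s)}\,\|R\|_\PP$. Therefore
\[
1.037\ge\|\Psi_11_{\mathcal B}\|_\PP\ge1.498\sqrt s-0.379\sqrt{1-s}.
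\]
For $s\ge0.699$ the right side exceeds $1.044$, which proves the lemma.
\end{proof}

For the short sums we use a mollifier. Let $\beta\ge20$, $v=4/\beta$ and
\[
m(x,r)=\frac3{v^3}e^{-\beta r}\Big((1-x)^2-\frac{v^2}6\Big)1_{x+r\le1-v}=e^{-\beta r}\sum_{j=0}^2r^jm_j(x+r).
\]
With $\hat m_j(\alpha)=\int_{-\infty}^{1-v}m_j(t)e^{\alpha t}dt$, put
\[
M_\beta=\frac{\sqrt{1680}}{2\pi i}\sum_j\int\hat m_j(\alpha)\Big(-\frac\partial{\partial s}\Big)^j
\frac{2\alpha^3F(\alpha)^2\phi(\alpha)^2}{s^2(2\alpha+s)^2F(\alpha+s)}\bigg|_{s=\beta}d\alpha.
\]
Moving the contour to the right shows that $M_\beta$ has degree $1-v$. So
\[
E_\beta=\Psi-g(v)M_\beta
\]
has degree $1$. Write $\mathcal D=-\beta\,d/d\beta$.

\begin{lemma}
With $t=20/\beta\le1$ we have
\begin{align*}
\|E_\beta\|&\le(0.004665+0.0157t)^{1/2}+0.08t^2,\\
\|\mathcal DE_\beta\|&\le(0.01211+0.0621t)^{1/2}+0.345t^2.
\end{align*}
\end{lemma}

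\begin{proof}
Let $b_v(\xi)=\frac1{24}(v-|\xi|)_+^2(v+2|\xi|)$. Comparing power series in $\alpha$, we see that
\[
\frac1{2\pi i}\int_{\re w>|\re\alpha|}\frac{e^{wv}dw}{w(w^2-\alpha^2)^2}=\int b_v(\xi)e^{\alpha\xi}d\xi.
\]
Apply \eqref{v3} with $\alpha_1=\alpha_2=\alpha$, $\alpha_3=w$. For any $v'$, the profile of $g(v')M_\beta/\sqrt{1680}$ is
\begin{equation}\label{profile}
(u_1-u_2)(\partial_{v'}-\partial_r)(b_{v'}*m)(x,0)-\mathcal J\varphi,\qquad
\varphi(x,r,u)=(\partial_{v'}^2-\partial_r^2)(b_{v'-u}*m),
\end{equation}
where the convolution is in $x$. The two components of $\mathcal J\varphi$ are
\[
\sum_{\rm cyclic}(u_1-u_2)\varphi(u_1+u_2,r,u_3)\quad\text{and}\quad C(u_2,u_1)-C(u_1,u_2),
\]
with $C(s,u)=\int_0^\infty(s+r)\varphi(s-r,r,u)\,dr$. Their squared norms are at most
\begin{equation}\label{J}
3\iiint\frac{x^3}6\varphi^2\qquad\text{and}\qquad2\iint C^2,
\end{equation}
all variables being positive. Since $\|k\wedge\psi\|\le\|k\|\|\psi\|$, the factor $3$ may be omitted if for each $r$ the function $\varphi$ is a function of $u$ times a function of $x$. Likewise the factor $2$ may be omitted if $C$ is a product.

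Take $v'=v$, and put $\zeta=1-u/v\in[0,1]$, $\varrho=r/v$, $\sigma=(1-x-r)/v-1$. Carrying out the convolution gives
\begin{equation}\label{phi}
\varphi=e^{-\beta r}\Big\{\big(v^{-1}k_0(\zeta)(1-x)^2+vk_1(\zeta)\big)1_{\sigma\ge0}+v(R_0+\varrho R_1+\varrho^2R_2)\Big\}.
\end{equation}
Here
\[
k_0=\tfrac32\zeta^2-2\zeta^4,\qquad k_1=-\tfrac14\zeta^2+\tfrac56\zeta^4-\tfrac4{15}\zeta^6.
\]
The $R_j$ come from the cutoff in $m$. With $a=(\zeta-|\sigma|)_+$ and $\epsilon=-\mathrm{sgn}\,\sigma$ they are
\begin{gather*}
R_0=\tfrac52A_0+6A_1+3A_2,\qquad R_1=6A_0+6A_1,\qquad R_2=3A_0,\\
A_0=-\zeta a^2+\tfrac23a^3+\epsilon\big(\tfrac14a^2-\tfrac23\zeta a^3+\tfrac13a^4\big),\\
A_1=\tfrac14\zeta a^2-\tfrac1{12}a^3-\tfrac16\zeta a^4+\tfrac1{15}a^5,\qquad
A_2=\epsilon\big(\tfrac1{12}\zeta a^3-\tfrac1{15}\zeta a^5+\tfrac1{45}a^6\big).
\end{gather*}
The first term of \eqref{profile} equals $(u_1-u_2)\big((1-x)_+^2-v^2\mathcal E(\tau)\big)$, where $\tau=(1-x)/v$, the function $\mathcal E$ is supported in $[0,2]$, and for $0\le a\le1$
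\begin{align*}
\mathcal E(a)&=\tfrac38a^2-\tfrac{17}{48}a^3-\tfrac1{24}a^4+\tfrac1{16}a^5+\tfrac1{60}a^6,\\
\mathcal E(2-a)&=\tfrac{13}{48}a^3-\tfrac13a^4+\tfrac{11}{80}a^5-\tfrac1{60}a^6.
\end{align*}
Thus $E_\beta$ has profile $\sqrt{1680}\,\big((u_1-u_2)v^2\mathcal E+\mathcal J\varphi\big)$. The function $\varphi$ is continuous, so we may differentiate it piecewise, using $\mathcal Dv=v$, $\mathcal D\zeta=1-\zeta$, $\mathcal D\sigma=-1-\sigma$, $\mathcal D\varrho=-\varrho$.

We now list the $L^2$-norms in the scaled variables; each is an integral of a polynomial:
\begin{gather*}
\|k_0\|^2=\tfrac{47}{1260},\qquad\|\mathcal Dk_0\|^2=\tfrac{61}{630},\qquad\|k_1\|,\ \|\mathcal Dk_1\|\le0.1001,\\
\|R_j\|\le0.11,\ 0.46,\ 0.31,\qquad\|\mathcal DR_j\|\le0.4,\ 1.35,\ 0.9\qquad(j=0,1,2),\\
\|\mathcal E\|\le0.056,\qquad\|2\mathcal E-\tau\mathcal E'\|\le0.17.
\end{gather*}
For the term with $k_0$ we have $C=\frac14k_0(\zeta)P(s)1_{s\le1-v}$, where
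\[
P(s)=\beta\int_0^\infty(s+r)(1-s+r)^2e^{-\beta r}dr.
\]
In $L^2(0,1)$ we have $\|P\|\le0.1402$ and $\|\mathcal DP\|\le0.055$, the worst case being $\beta=20$. For fixed $\varrho$, the derivative of the last term of \eqref{phi} has norm in $(\sigma,\zeta)$ at most
\[
ve^{-4\varrho}(0.51+1.79\varrho+3.05\varrho^2+1.24\varrho^3).
\]
We substitute these bounds in \eqref{J}, using $x,s\le1$ for the terms with $R_j$ and $\mathcal E$. The resulting bounds for the norms are:
\[
\begin{array}{c|cc|cc}
&E_\beta\text{ in }\mathcal H_3&E_\beta\text{ in }\mathcal H_2&\mathcal DE_\beta\text{ in }\mathcal H_3&\mathcal DE_\beta\text{ in }\mathcal H_2\\\hline
k_0&\|k_0\|/\sqrt8&0.125\sqrt t&\|\mathcal Dk_0\|/\sqrt8&0.249\sqrt t\\
k_1&0.012t^2&0.012t^2&0.031t^2&0.036t^2\\
R_j&0.036t^2&0.034t^2&0.178t^2&0.187t^2\\
\mathcal E&0&0.017t^2&0&0.051t^2
\end{array}
\]
The lemma follows by the triangle inequality, since $\mathcal H_2$ and $\mathcal H_3$ are orthogonal.
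\end{proof}

The errors in Lemma 6 do not tend to zero with $v$, so we cannot use it on all scales. For very small $v$ we pass to the repeated integrals $I^kg$, where $Ig(v)=\int_{-\infty}^vg$. The bias will compensate for this.

Put $\beta_0=20$ and $\beta_k=4\cdot10^9k^4$. For $0\le k\le K$, $A=k+4$ and $\beta_k\le\beta\le\beta_{k+1}$ define
\[
Y_{k,\beta}(u)=\frac{(4/\beta)^3(A-1)!}{6(A/\beta)^{A-1}}\,I^kg(u)M_\beta,\qquad
E_{k,\beta}=\Psi-Y_{k,\beta}(A/\beta).
\]
Then $E_{0,\beta}=E_\beta$, and every $E_{k,\beta}$ has degree at most $1+10^{-8}$. Put also $t_k=A/\beta_k$, $s_k=2w_k^{-1}\ln(2/w_k)$ and
\[
H_0=0,\qquad H_k=s_k\int_{-\infty}^{t_k}|Y_{k,\beta_k}(u)|\,du\quad(k\geq1).
\]

\begin{lemma}
We have $\displaystyle\sum_{k=0}^K\PE\Big(\sup_{\beta_k\le\beta\le\beta_{k+1}}|E_{k,\beta}|+H_k\Big)^2\le0.295$.
\end{lemma}

\begin{proof}
We use Lemma 3 and the inequality
\[
\sup_{[a,b]}E^2\le\tfrac12E(a)^2+\tfrac12E(b)^2+\int_a^b|EE'|.
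\]
Lemma 6 implies
\[
\|E_\beta\|\|\mathcal DE_\beta\|\le0.00752+0.032t+0.072t^2+0.028t^4.
\]
So the term $k=0$ is at most
\[
0.0272+0.00752\ln(2\cdot10^8)+0.032+0.036+0.007<0.246.
\]

Let $k\ge1$, so that $v=4/\beta\le10^{-9}k^{-4}$. Integrate \eqref{profile} $k$ times in $v'$. The leading terms are obtained by treating the factor $(1-x)^2$ of $m$ as a constant. For $Y_{k,\beta}(A/\beta)$ they give the profile of $\Psi$, and in place of the first term of \eqref{phi} they give
\[
\frac\beta A\,k_*\Big(1-\frac{\beta u}A\Big)e^{-\beta r}(1-x)^21_{\sigma\ge0},\qquad
k_*(\zeta)=\frac{(A-1)\zeta^{A-2}-A\zeta^A}2.
\]
The squared $\mathcal H_3$-norms of this term and of its derivative are at most
\begin{align*}
\frac{\|k_*\|^2}{2A}&=\frac{4A^2-4A-1}{8A(2A-3)(4A^2-1)}<\frac1{14A^2},\\
\frac{\|(1-\zeta)k_*'\|^2}{2A}&=\frac{12A^3-24A^2-5A+2}{8A(2A-5)(2A-3)(4A^2-1)}<\frac1{6A^2}.
\end{align*}
The corresponding $\mathcal H_2$-norms carry a factor $\sqrt v$ and are below $10^{-3}/A$. The remaining terms are averages, of total weight less than $11$, of the polynomials of degree at most $6$ from the proof of Lemma 6, now with $\zeta\le A/4$. Their norms, with or without $\mathcal D$, are at most $10^6A^7v^2<10^{-6}/A$. Hence
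\[
\sum_{k\ge1}\PE\sup_\beta E_{k,\beta}^2\le1.001\sum_{k\ge1}\frac1{(k+4)^2}\Big(\frac1{14}+\frac{4\ln(1+1/k)}{\sqrt{84}}\Big)<0.0415.
\]

The same computation gives $\|Y_{k,\beta_k}(u)\|\le(u/t_k)^{A-1}+0.28/A$ for $0\le u\le t_k$. Therefore $\|H_k\|_\PP\le1.3s_k/\beta_k$ and $\sum\PE H_k^2<0.015^2$. It remains to note that $(\sqrt{0.0415}+0.015)^2<0.048$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $\mathcal G$ be the event that $\mathcal B$ fails, $|\Psi|\ge0.01$, and
\begin{equation}\label{good}
\sup_\beta|E_{k,\beta}|+H_k\le0.999|\Psi|\qquad(0\le k\le K).
\end{equation}
By Lemmas 5 and 7, $\PE\Psi^21_{\mathcal G}\ge0.004$. On $\mathcal G$ we have $\Psi\ll|g(4/5)g(1/5)|$. Lemma 4(i) gives $\PE g(4/5)^4\le T^{O(1)}$, and Lemmas 1 and 2 give $\PE g(1/5)^8\le T^{O(1)}$. By H\"older's inequality, $\PP(\mathcal G)\ge T^{-O(1)}$.

By Lemmas 1 and 2, the polynomials $M_\beta$, $g(v)$ for $v\le1$, and their derivatives have second moments at most $T^{O(1)}$. After removing a negligible event we may assume that $|M_\beta|,|g(v)|\le e^K$ throughout. Then $|g|\ge e^{-2K}$ on $[\frac15,1.0004]$.

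By \eqref{good}, $Y_{k,\beta}(A/\beta)$ always has the sign of $\Psi$. In particular, $M_\beta$ never vanishes and has constant sign. So all the numbers $I^kg(A/\beta)$ have one sign. The rest of the argument is linear in $g$, so we may suppose that this sign is positive. Then \eqref{good} gives
\begin{equation}\label{margin}
I^kg\ge K^{-6K}\text{ on }[A/\beta_{k+1},t_k],\qquad
I^kg(t_k)-s_k\int_{-\infty}^{t_k}|I^kg|\ge K^{-6K},
\end{equation}
the second inequality being for $k\ge1$.

Let $\rho$ be Dickman's function and $\rho_k(u)=e^{-\gamma}w_k^{-1}\rho(u/w_k)$, where $\gamma$ is Euler's constant. The Laplace transform of $\rho_k$ is the $k$-th factor of $B$. So if $g_0=g$ and $g_k=\rho_k*g_{k-1}$, then $g_K=G$. The ratio $-\rho'/\rho$ is increasing and is at most $\ln(u\ln^2u)$ for $u\ge e^4$ \cite[Lemma 1]{Hil}. Hence $0\le-\rho_k'\le s_k\rho_k$ on $[0,2]$. Also $\rho_k$ is constant on $[0,w_k]$. Therefore on $(-\infty,t_k]$ both $g_k$ and $Ig_{k-1}$ are multiples of $I^kg$ by constants at least $1$.

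We show by induction that $g_k\ge2^{-k}K^{-6K}$ on $[A/\beta_{k+1},1.0004]$. This is known for $k=0$, and for $v\le t_k$ it follows from \eqref{margin}. For $v\ge t_k$, integration by parts gives
\[
g_k(v)\ge\rho_k(v-t_k)\Big(Ig_{k-1}(t_k)-s_k\int_{-\infty}^{t_k}|Ig_{k-1}|\Big)+\int_{t_k}^v\rho_k(v-u)g_{k-1}(u)\,du.
\]
Both terms are non-negative. The first is large enough if $v-t_k\le w_k$, and the second is large enough otherwise. The case $k=K$ proves the theorem.
\end{proof}

\section{Proof of Theorem 2}

It remains to pass from $G$ to the sharp sums, and to treat very short and very long intervals. Put
\[
V_1=1_{(0,1]},\qquad V_2(t)=\frac{1-\cos2\pi t}t,
\]
and let $\tilde V$ denote the Mellin transform. Both weights are non-negative.

\begin{lemma}
Outside a negligible event, $S_p(N)>0$ and $S_p(p/N)>0$ for all real $N$ with $2\le N\le z^{1/100}$.
\end{lemma}

\begin{proof}
Let $\Sigma_V(N)=\sum_{n\le X^{3/4}}\chi_p(n)V(n/N)$. Then $S_p(N)=\Sigma_{V_1}(N)$, and P\'olya's expansion gives
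\[
S_p(p/N)=\frac{\sqrt p}{\pi N}\Sigma_{V_2}(N)+O(X^{1/3}).
\]
So it suffices to prove that $\Sigma_V(N)\ge X^{-o(1)}$ for both weights. We may confine $N$ to a dyadic interval $[N_0,2N_0]$. Moments are transferred from $\E_*$ to $\PE$ by Lemma 2. Since $\E_*f(n)\ge0$ for all $n$, the even norms of $\sum c_nf(n)$ do not decrease when $c_n$ is replaced by a majorant of $|c_n|$. Put $Y=\exp((\ln T)^{5/4})$.

\emph{The tail of $\Sigma_{V_2}$.} For $X^{1/100}\le M\le X^{3/4}$, Bernstein's inequality and the quadratic large sieve give
\[
\sum_{p\le X^{1+o(1)}}\sup_\xi\Big|\sum_{M<n\le2M}\frac{\chi_p(n)e^{in\xi}}n\Big|^4\ll X^{1+\varepsilon}\Big(\frac1M+\frac MX\Big),
\]
and the same holds for a subinterval. By \eqref{count}, the terms $n>X^{1/100}$ contribute $O(X^{-c})$ outside a negligible event.

Now let $N_0\le M\le X^{1/100}$ and $1/2+1/T\le\sigma\le0.9$. By majorization, Lemma 1 and Sobolev's inequality, the supremum over $N$ of the part $n\asymp M$ has twentieth moment at most
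\[
T^{O(1)}(M/N_0)\big(N_0M^{\sigma-1}B_*(\sigma)\big)^{20}.
\]
So for given $\sigma$ and $H\ge Y$, outside a negligible event, the part $n\gg HN_0$, cut off sharply or smoothly, is
\begin{equation}\label{tail}
\ll N_0^\sigma B_*(\sigma)H^{-1/25}+X^{-c}.
\end{equation}

Write $\kappa_j(\sigma)=(-1)^j(\ln B_*)^{(j)}(\sigma)$, so that $\kappa_1(0.9)\asymp y^{0.1}$.

\emph{The case $\ln N_0\le\kappa_1(0.9)$.} Let $\zeta_y(\sigma)=\prod_{q\le y}(1-q^{-\sigma})^{-1}$. By \cite[Theorems 1 and 2]{HT}, for $\ln x\le y\le x$ the number of $y$-smooth integers up to $x$ is $\gg x^\alpha\zeta_y(\alpha)/\sqrt{\ln x\ln y}$, where $\alpha$ minimizes the numerator. So there is $\sigma\in[0.89,1]$ for which $\gg N^\sigma\zeta_y(\sigma)y^{-0.06}$ smooth numbers lie below $N/2$; if $\ln N\ll\ln y$, take $\sigma=1$. Multiplying them by powers of $2$, we find $\gg N^\sigma\zeta_y(\sigma)y^{-0.16}$ smooth numbers in $(N/4,N/2]$. This is also a lower bound for the contribution of smooth $n$ to $\Sigma_V$.

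Let $m=[y^{0.3}]$. The terms $n>e^m$ are insignificant by \eqref{tail} with $\sigma=0.9$. Since $V(t)\ll t^{-\sigma}$, the non-smooth $n\le e^m$ give a sum of $L^{4m}$-norm
\[
\ll N^\sigma\zeta_y(\sigma)\,\|L(\sigma)/\zeta_y(\sigma)-1\|_{4m}\ll N^\sigma\zeta_y(\sigma)(K+\sqrt m)y^{-0.39}.
\]
Here we used that $\ln(L/\zeta_y)$ is sub-Gaussian with mean $O(Ky^{-0.39})$ and variance parameter $O(y^{-0.78})$. So this sum exceeds $N^\sigma\zeta_y(\sigma)y^{-0.2}$ with probability $O(e^{-10m})$. A union bound over a net of $e^{3m}$ values of $N$, containing the integers, finishes this case.

\emph{The case $\ln N_0>\kappa_1(0.9)$.} Choose $\sigma<0.9$ with $\kappa_1(\sigma)=\ln N_0$. Then $\sigma-1/2\ge K/\ln z$. Put $\ell=\max((\sigma-1/2)^{-1},\ln y)$. The prime number theorem gives $K\ell^2\ll\kappa_2\le T^3$ and $\kappa_3\ll\ell\kappa_2$. Moreover,
\[
\frac{|B_*(\sigma+it)|}{B_*(\sigma)}\le
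\begin{cases}e^{-c\kappa_2t^2},&|t|\le c/\ell,\\ e^{-c'K},&c/\ell\le|t|\le Y^2.\end{cases}
\]
For the second bound use the primes with $\ln q\asymp1/|t|$ if $|t|\le c/\ln y$. Otherwise use the primes $q\le y$ and the Vinogradov--Korobov region, as in \cite[Lemma 8]{HT}; they give $\sum(1-\cos(t\ln q))q^{-\sigma}\gg y^{0.09}$.

Let $L_z$ be the Euler product of $L$ over $q\le z$, and let $J=\ln(L_z/B_*)$. For $\re s\ge1/2$,
\[
J(s)=\sum_{y<q\le z}(f(q)-\E_*f(q))q^{-s}+O(\ln T).
\]
This sum is sub-Gaussian with variance parameter $O(\ln T)$. Take its moments of order $2[(\ln T)^{1.3}]$, integrate them over $s$ and use subharmonicity. Outside a negligible event we get
\[
|J(s)|\le(\ln T)^{6/5}(1+|s|/Y^2)^{1/3}\qquad(1/2+1/T\le\re s\le2).
\]
In particular, $J'(\sigma+it)\ll\ell(\ln T)^{6/5}$ for $|t|\le1$.

Let $V^\flat$ be $V_1$ smoothed on the scale $1/Y$, or $V_2$ cut off smoothly at $Y$. Then $\tilde V^\flat(\sigma)\gg1$, the function $\tilde V^\flat(\sigma+it)$ and its derivative are bounded, and $\tilde V^\flat(\sigma+it)\ll\exp(-\sqrt{|t|/Y})$ for $|t|\ge Y^2$. In the integral of $B_*(s)e^{J(s)}\tilde V^\flat(s)N^s$ over $\re s=\sigma$, the bounds above show that only $|t|\le K^{0.1}/\sqrt{\kappa_2}$ matter. There $J$ and $\tilde V^\flat$ vary by $o(1)$. Hence
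\[
\Sigma_{V^\flat}(N)\sim\frac{\tilde V^\flat(\sigma)N^\sigma B_*(\sigma)e^{J(\sigma)}}{\sqrt{2\pi\kappa_2}}\ge N^\sigma B_*(\sigma)Y^{-o(1)}.
\]

For $V_2$ we conclude by \eqref{tail}. For $V_1$ put $D(s)=\sum_{n\le z}f(n)n^{-s}$. By Perron's formula the error caused by smoothing is
\[
\ll1+N^\sigma\int_{|t|\le z^2}|D(\sigma+it)|\frac{dt}{Y+|t|}.
\]
Majorize an interval of length $Y$ by a Fej\'er kernel and use $\E_*f(n)\ge0$, as in Wirsing's majorant principle \cite[Ch.~7]{Mont}. For every $\tau$ this gives
\[
\E_*\int_\tau^{\tau+Y}|D(\sigma+it)|^4dt\ll\int\frac{\E_*|L(\sigma+it)|^4}{1+(t/Y)^2}dt\le T^{O(1)}B_*(\sigma)^4.
\]
So outside a negligible event the error is $\ll N^\sigma B_*(\sigma)Y^{-1/5}$, which is sufficient.
\end{proof}

Fix a smooth $\omega\ge0$ of compact support and integral $1$, and put $\hat\omega(t)=\int\omega(u)e^{itu}du$.

\begin{lemma}
Outside a negligible event, $\sup_v|G(v)|\le e^K$ and
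\[
\int|L(\tfrac12+it,\chi_p)|\,|\hat\omega(tX^{-2/5})-\phi(iTt)|\frac{dt}{1+|t|}\le U^{-K/4}B_*(1/2).
\]
\end{lemma}

\begin{proof}
For $U/(4T)\le|t|\le X$ the Vinogradov--Korobov region gives
\[
\sum_{y<q\le z}\frac{1-\cos(t\ln q)}q\ge\frac23\ln U.
\]
Hence $|B_*(s)|\le U^{-K/2}B_*(1/2)$ for $s=\sigma+it$ with $1/2\le\sigma\le1/2+3/T$.

Let $\Omega$ be a cutoff equal to $1$ up to $0.71$ and to $0$ beyond $0.72$, and put
\[
D_1(t)=\sum_n\chi_p(n)n^{-1/2-1/T-it}\,\Omega(\ln n/\ln X).
\]
Use the approximate functional equation \cite[Theorem 5.3]{IK} with the test function $e^{u^2}\phi(10Tu)/\phi(0)$. For $|t|\le X^{0.41}$ it gives
\[
L(\tfrac12+it,\chi_p)\ll T\int|D_1(t+\tau)\phi(10+10iT\tau)|\,d\tau+X^{-1}.
\]
The range $|\tau|>U/(2T)$ carries weight $O(e^{-U^{1/5}})$. Apply Lemma 4(i) to $|D_1|^2$. We obtain
\[
\|L(\tfrac12+it)\|_\PP\le T^{O(1)}B_*(1/2)\qquad(|t|\le X^{0.41}),
\]
with an extra factor $U^{-K/2}$ when $|t|\ge U/T$. For $|t|\le U/T$ the difference $\hat\omega-\phi$ is $O(e^{-U^{1/5}})$, and the range $|t|>X^{0.41}$ is handled by the trivial bound. Both assertions now follow from Markov's inequality.
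\end{proof}

\begin{proof}[Proof of Theorem 2]
Let $p$ satisfy the conclusions of Theorem 3 and of Lemmas 8 and 9. The set of such primes has probability at least $T^{-O(1)}$. By \eqref{count} it contains at least $X^{1-o(1)}$ primes, all of size $X^{1+o(1)}$. We show that $p\in\mathcal L^+$.

By Burgess's bound \cite[Ch.~12]{IK}, a sum of $\chi_p$ over an interval of length $O(xX^{-2/5})$ is $\ll1+\sqrt x\,X^{-1/5}p^{3/16+\varepsilon}$. We smooth $S_p$ on this scale by means of $\omega$ and apply Lemma 9. For $z^{1/100}\le x\le p$ this gives
\[
\frac{S_p(x)}{\sqrt x}=\frac1{2\pi}\int L(\tfrac12+it,\chi_p)\phi(iTt)\frac{x^{it}\,dt}{1/2+it}+O\big(U^{-K/4}B_*(1/2)\big).
\]
Since $\chi_p$ is odd, its functional equation can be written as
\[
\frac{L(1-s,\chi_p)}{1-s}=\frac{p^{s-1/2}}\pi\tilde V_2(s)L(s,\chi_p).
\]
As $\phi$ is even, the main term multiplied by $\kappa T$ is equal to each of
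\[
\int_0^\infty V_1(t)\,G\Big(\frac{\ln xt}T\Big)\frac{dt}{\sqrt t},\qquad
\frac1\pi\int_0^\infty V_2(t)\,G\Big(\frac{\ln(pt/x)}T\Big)\frac{dt}{\sqrt t}.
\]
We use the first expression for $z^{1/100}\le x\le\sqrt p$ and the second for $\sqrt p\le x\le pz^{-1/100}$. In either case the argument of $G$ lies in the range of Theorem 3 when $|\ln t|\le\sqrt T$. The other $t$ contribute $O(e^{K-\sqrt T/2})$.

The weights $V_1,V_2$ are non-negative, and $K^{-8K}$ is much larger than $T^{O(1)}U^{-K/4}$. So $S_p(x)$ has one and the same strict sign for all $x\in[z^{1/100},pz^{-1/100}]$. By Lemma 8 this sign is positive, and $S_p(x)>0$ on the rest of $[1,p/2]$ as well. Finally, $S_p(p-1-n)=S_p(n)$ and $S_p$ has period $p$. Therefore $p\in\mathcal L^+$.
\end{proof}

\section{Numerical values and conclusions}

Apart from integrals of polynomials and rapidly convergent series, the proof uses three numerical integrals, those arising from \eqref{pm} and \eqref{length}. Table 1 lists the integrands at $t=j/12$ and $w=1/5+j/40$. Simpson's rule gives $0.0919$, $0.3017$ and $0.695$, while the proof uses the bounds $0.093$, $0.304$ and $0.7$.

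\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c||c|c|c|c|}
\hline
$j$&$\|\psi_+'\|$&$\|\psi_-'\|$&\eqref{length}&$j$&$\|\psi_+'\|$&$\|\psi_-'\|$&\eqref{length}\\\hline
0&0&0&4.076&7&0.1132&0.3792&2.168\\
1&0.0718&0.0808&3.713&8&0.0878&0.3935&1.864\\
2&0.1211&0.1555&3.414&9&0.0612&0.4020&1.533\\
3&0.1488&0.2224&3.157&10&0.0354&0.4064&1.150\\
4&0.1571&0.2796&2.923&11&0.0132&0.4080&0.666\\
5&0.1508&0.3247&2.694&12&0&0.4082&0\\
6&0.1350&0.3572&2.447&&&&\\\hline
\end{tabular}
\caption{The three integrands in the proof of Lemma 5.}
\end{table}

The restriction to a sequence of $x$ in Theorem 2 comes only from possible exceptional zeros in Lemma 2. The true order of $|\mathcal L^+\cap[1,x]|$ remains open. Our lower bound loses more than any power of $\ln x$, because the bias grows as the primes $q$ get smaller. It seems likely that the relative density of $\mathcal L^+$ decays like a fixed power of $\ln x$.

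\end{document}
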